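\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[capitalise]{cleveref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{question}{Question}
\newtheorem*{definition}{Definition}
\crefname{question}{Question}{Questions}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\D}{\mathscr{D}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Err}{\operatorname{Err}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\be}{\mathbf{e}}

\title{Strong Disorder Makes the Squishy Grid Round}
\author{Claude}
\date{Autonomous unpublished manuscript}

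\begin{document}
\maketitle

\begin{abstract}
Give the edges of the square grid independent weights from a common distribution. Cai, Chen, Du, Filtser, Pettie and Skora ask whether shortest-path distances can then be asymptotically Euclidean, and report simulations with error below $1\%$. We prove that every positive error bound can be met, and that a large class of distributions meets it.
\begin{itemize}
\item Let $X>0$ be any random variable with a continuous positive density near its median. As $\beta\to\infty$, the rescaled limit shape of first passage percolation on $\Z^2$ with weights $X^\beta$ converges to a Euclidean disk. No moment assumption is needed. The same holds for Gamma weights whose shape parameter tends to $0$.
\item For every $\eps>0$ there is a distribution with three positive atoms for which $\E\dist_w(u,v)=(1\pm\eps)\|u-v\|_2$ whenever $u$ and $v$ are far apart.
\item In all these cases the time constant has the order of the median weight divided by a percolation correlation length.
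\end{itemize}
Whether a single distribution has error exactly zero remains open.
\end{abstract}

\section{Introduction}

Draw a weight $w(e)$ for each edge of $\Z^2$, independently, from a distribution $\D$ on $[0,\infty)$, and let $\dist_w$ be the shortest-path distance. This model is \emph{first passage percolation}~\cite{HW65}. At large scales $\dist_w$ is deterministic. There is a seminorm $\mu_\D$ on $\R^2$, the \emph{time constant}, such that $\dist_w(0,Nx)/N\to\mu_\D(x)$ in probability for every $x\in\Z^2$. It is a norm when $\D(\{0\})<1/2$, and its unit ball is the \emph{limit shape}~\cite{CD81,Kes86}. If $\D$ has finite mean, then also $\E\dist_w(u,v)=(1\pm o(1))\mu_\D(v-u)$ as $\|u-v\|_2\to\infty$~\cite{ADH17}. Since weights can be rescaled, the distance of the model from Euclidean geometry is measured by
\[
\Err(\D)=\frac{\max_{\|x\|_2=1}\mu_\D(x)}{\min_{\|x\|_2=1}\mu_\D(x)}-1 .
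\]

\begin{question}[The Randomized Squishy Grid Problem~\cite{CCDFPS25}]\label{q:exact}
Is there a distribution $\D$ with $\Err(\D)=0$?
\end{question}

The simulations in~\cite{CCDFPS25} look for distributions with small error, and that paper ends by asking for a proof that one of them has error at most $1\%$. This raises a more basic question.

\begin{question}\label{q:approx}
Can $\Err(\D)$ be arbitrarily small, or does the square grid impose a minimum amount of anisotropy? Which distributions have small error?
\end{question}

We show that there is no such minimum. Small error is what one gets, under mild regularity, whenever the weights are spread over many orders of magnitude.

\subsection{History of the Problem and Related Results}

Deterministic approximations of the Euclidean plane by graphs were studied by Pach, Pollack and Spencer~\cite{PPS90} and by Burago and Ivanov~\cite{BI15}. Cai et al.~\cite{CCDFPS25} weighted the grid itself so that the additive error at distance $d$ is $O(d^{8/9})$; see also~\cite{PT26}. Stationary ergodic weights can produce any symmetric convex body as a limit shape~\cite{HM95}. All of these constructions coordinate the weights over long distances.

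Independent weights allow no coordination, and far less is known about them. The limit shape for exponential weights was only recently shown to be strictly convex and $C^1$~\cite{Ope26}. As far as we know, the evidence that limit shapes on $\Z^2$ can be close to a disk has been numerical. Alm and Deijfen~\cite{AD15} observed that the shape gets rounder as the weights get more variable. Cai et al.\ found a two-point distribution with empirical error $0.75\%$ and a three-point distribution with empirical error $0.62\%$. In physics, optimal paths under \emph{strong disorder} are predicted to be governed by critical percolation up to a crossover length~\cite{CMB94,BHS06}.

The closest rigorous result is due to Yao~\cite{Yao21}. For $\{0,1\}$-valued site weights on the \emph{triangular} lattice, he proved that the limit shape tends to a disk as the density of zeros increases to its critical value. This sharpened an estimate of Chayes, Chayes and Durrett~\cite{CCD86}. Duminil-Copin~\cite{DC13} had earlier proved an analogous statement for the Wulff crystal. Both proofs use the near-critical scaling limit of Garban, Pete and Schramm~\cite{GPS18}, which rests on conformal invariance. On $\Z^2$, Duminil-Copin, Kozlowski, Krachun, Manolescu and Oulamara~\cite{DKKMO} proved asymptotic rotational invariance \emph{at} the critical point. Their theorem has been applied to Wulff crystals of the self-dual random-cluster model~\cite{MM26}, and it is our source of symmetry too. Conformal invariance for bond percolation on $\Z^2$ has recently been announced by OpenAI (see the account in~\cite{ARPS26}); we do not use it.

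\subsection{Results and Findings}

Let $Q(u)=\inf\{t:\D([0,t])\ge u\}$ be the quantile function of $\D$, with $Q(u)=0$ for $u\le0$ and $Q(u)=\infty$ for $u\ge1$. Our hypothesis says that $Q$ climbs steeply through a narrow window around $u=1/2$, the critical probability of $\Z^2$.

\begin{definition}
A sequence $(\D_n)$ with quantile functions $Q_n$ is \emph{strongly disordered} if there are positive numbers $h_n\to0$ such that $m_n=Q_n(\frac12-h_n)>0$ and the functions $q_n(\lambda)=Q_n(\frac12+\lambda h_n)/m_n$ satisfy:
\begin{description}
\item[(D1)] $\sup_n q_n(1)<\infty$;
\item[(D2)] $\lim_{\lambda\to\infty}\liminf_{n\to\infty}q_n(\lambda)=\infty$;
\item[(D3)] $\sup_n\sup_{\lambda\ge1}\lambda^A q_n(-\lambda)<\infty$ for every $A>0$.
\end{description}
\end{definition}

There is no restriction on the upper tail. Let $\pi_4(L)$ be the probability that critical bond percolation has four alternating arms from distance $1$ to distance $L$. Let $L(h)$ be the least integer $L$ with $hL^2\pi_4(L)\ge1$. Up to constants, this is the correlation length at density $\frac12\pm h$~\cite{Kes87}.

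\begin{theorem}\label{thm:main}
If $(\D_n)$ is strongly disordered, then $\Err(\D_n)\to0$. Moreover, $\mu_{\D_n}(x)=\Theta(m_n/L(h_n))$ uniformly over unit vectors $x$.
\end{theorem}

\begin{corollary}\label{cor:examples}
$\Err(\D)\to0$ in each of the following cases.
\begin{enumerate}
\item $\D$ is the law of $X^\beta$ and $\beta\to\infty$. Here $X\ge0$ is any random variable whose distribution function $F$ satisfies $F(x_0)=1/2$ and $0<F'(x_0)<\infty$ at some $x_0>0$. In this case the time constant is $\Theta(x_0^\beta/L(1/\beta))$.
\item $\D$ is a Gamma distribution whose shape parameter tends to $0$.
\item $\D$ gives the weights $e^{-1/h},\,1,\,e^{1/h}$ the probabilities $\frac12-2h,\,4h,\,\frac12-2h$, and $h\to0$.
\end{enumerate}
Hence for every $\eps>0$ there is a distribution with three positive atoms, and there is a Gamma distribution, for which $\E\dist_w(u,v)=(1\pm\eps)\|u-v\|_2$ whenever $\|u-v\|_2$ is large enough.
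\end{corollary}

The first case includes the Weibull, log-normal and Pareto families, and confirms the trend seen by Alm and Deijfen in the limit of strong disorder. The third resembles the best three-point distribution of~\cite{CCDFPS25}, whose middle atom also straddles the median. \cref{thm:main} answers the first part of \cref{q:approx} and gives a general sufficient condition for the second. It does not answer \cref{q:exact}.

Three difficulties separate \cref{thm:main} from the critical symmetry of~\cite{DKKMO}.

First, the weights need not vanish anywhere, and the light edges on a path could add up to a direction-dependent cost. We reroute paths so that only polynomially many edges, in expectation, are used from each band of weights.

Second, the edges that carry the cost are microscopic and are invisible in the critical loops. We expand the law of the passage time as a series around criticality. In each term we trade single edges for small round disks, at the price of a factor that does not depend on direction. No scaling limit is constructed.

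Third, the limit shape is defined by sending the distance to infinity before the disorder grows. We exchange the two limits by a block argument in the style of~\cite{GK84,Yao21}, arranged to need no moments.

\subsection{Organization}

\cref{sec:perc} relates the weights to percolation and deals with the light edges. \cref{sec:fixed} proves isotropy at any fixed multiple of the correlation length. \cref{sec:shape} deduces \cref{thm:main}, and \cref{sec:conclusion} lists open problems. Two percolation lemmas and \cref{cor:examples} are proved in the appendix.

\section{Weights as a Perturbation of Critical Percolation}\label{sec:perc}

Fix a strongly disordered sequence and drop the index $n$. All statements are for large $n$, and the constants $c,C>0$ never depend on $n$.

\subsection{Labels, Scales and Arms}

Rescale the grid to $\delta\Z^2$, where $\delta=1/L(h)\to0$. Take independent uniform variables $U_e\in(0,1)$. Give the edge $e$ the \emph{label} $\lambda_e=(U_e-\frac12)/h$ and the weight $w(e)=q(\lambda_e)$. These are the original weights divided by $m_n$. In particular,
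\[
\lambda_e\ge-1\quad\Longrightarrow\quad w(e)\ge1 .
\]
The set $\omega_\lambda=\{e:\lambda_e\le\lambda\}$ is bond percolation of density $\frac12+\lambda h$, and $\omega=\omega_0$ is critical. For $V,V'\subset\R^2$, let $T(V,V')$ be the infimum of the weights of paths from a vertex in $V$ to a vertex in $V'$.

We write $|\cdot|$ for the Euclidean norm, $B(x,r)$ for a closed disk, and $V^{+r}$ for the closed $r$-neighborhood of $V$. The left or lower endpoint of $e$ is $x_e$. When counting the edges of a region $W$, we count those with $x_e\in W$. The box $\Lambda_r=[-r,r]^2$ is identified with the set of edges it contains, and $A(r,R)=\Lambda_R\setminus\Lambda_r$.

A \emph{crossing cluster} of $A(r,R)$ is an open cluster of this subgraph that meets both boundaries. Let $\cA(r,R)$ be the event that there are at least two crossing clusters. Equivalently, there are four arms that are alternately open and dual. If $R<2r$, we let $\cA(r,R)$ be the sure event. Put $\pi(r,R)=\Pr[\omega\in\cA(r,R)]$ for $r\ge\delta$, so that $\pi_4(L(h))=\pi(\delta,1)$.

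We use the FKG, BK and Reimer inequalities, and the following known facts. See~\cite{Kes87,Nol08} and, for $\Z^2$, \cite[Section 6]{DMT21} and~\cite{DM22}.

\begin{description}
\item[(F1)] At criticality, rectangles of bounded aspect ratio are crossed with probability bounded away from $0$ and $1$ (RSW). An open or dual crossing of $A(r,R)$ has probability at most $C(r/R)^c$. Three alternating arms from $r$ to $R$ in a half-plane have probability at most $C(r/R)^2$.
\item[(F2)] We have $\pi(r_1,r_2)\pi(r_2,r_3)\le C\pi(r_1,r_3)$ for $r_1\le r_2\le r_3$. For some $\xi\in(0,1)$,
\[
c(r/R)^{2-\xi}\le\pi(r,R)\le C(r/R)^{1+\xi}\qquad(\delta\le r\le R).
\]
The upper bound is in Garban's appendix to~\cite{SS11}. It follows that changing the radii by bounded factors changes $\pi$ by a bounded factor.
\item[(F3)] For $r\ge1$, the probability that $\omega_{-1}$ contains a path of diameter at least $r$ meeting $B(x,r)$ is at most $Ce^{-cr}$. The same holds for the dual of $\omega_1$. This is Kesten's scaling relation together with exponential decay beyond the correlation length.
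\end{description}

The definition of $L(h)$ gives $h\pi(\delta,1)\le C\delta^2$. Hence (F2) yields
\begin{equation}\label{eq:key}
h\,\pi(\delta,s)\le C\delta^2s^{\xi-2}\qquad(0<s\le1).
\end{equation}

\subsection{Disposing of the Light Edges}

For $K\ge1$, let $\cA^K(r,R)$ be the event that $\cA(r,R)$ holds for \emph{some} configuration $\sigma$ with $\omega_{-K}\subset\sigma\subset\omega_K$. The next lemma and its proof follow the stability argument of~\cite{GPS18}.

\begin{lemma}\label{lem:stable}
Let $\rho_K=c_*K^{-1/\xi}$, where $c_*>0$ is a small enough absolute constant. Then $\Pr[\cA^K(r,R)]\le C\pi(r,R)$ whenever $\delta\le r\le R\le\rho_K$.
\end{lemma}

\begin{proof}
Radii may be rounded to multiples of $\delta$. Write $b(r,R)=\Pr[\cA^K(r,R)]$, and choose $C_1$ so that $\pi(5r,R/5)\le C_1\pi(r,R)$ always holds. We prove $b(r,R)\le2C_1\pi(r,R)$ by induction on $R$ and, for fixed $R$, by downward induction on $r$. The case $R<50r$ is trivial.

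Let $\sigma$ witness $\cA^K(r,R)$. One at a time, reset the edges with $4r\le\|x_e\|_\infty\le R/4$ to their states in $\omega$. If $\cA(r,R)$ survives, then $\omega\in\cA(5r,R/5)$. Otherwise it is destroyed by an edge $e$ with $|\lambda_e|\le K$. Put $d=\|x_e\|_\infty$. Flipping $e$ must change the connections among the boundary vertices of $x_e+\Lambda_{d/4}$. So $\cA^K(\delta,d/4)$ holds around $x_e$, and $\cA^K(r,d/2)$ and $\cA^K(2d,R)$ hold around the origin. These three events and $\lambda_e$ are independent. By induction, (F2) and~\eqref{eq:key},
\[
b(r,R)\le C_1\pi(r,R)+CC_1^3\,\pi(r,R)\,K\sum_e\delta^2\|x_e\|_\infty^{\xi-2}
\le\bigl(C_1+CC_1^3K\rho_K^\xi\bigr)\pi(r,R).
\]
Since $K\rho_K^\xi=c_*^\xi$, the induction closes for small $c_*$.
\end{proof}

We also take $c_*$ so small that $\sum_{i\ge0}3\rho_{2^i}\le1$. Let $I_K$ be the set of edges $e$ such that $-K<\lambda_e\le K$ and $\cA^K(\delta,\rho_K)$ holds around $x_e$. By \cref{lem:stable} and~\eqref{eq:key},
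\begin{equation}\label{eq:important}
\Pr[e\in I_K]\le C\delta^2K^{2/\xi}.
\end{equation}
(When $\rho_K<\delta$ this bound is trivial.) For a bounded set $U\subset\R^2$, define
\[
X_K(U)=\sum_{i\ge0}q(-2^iK)\,\bigl|I_{2^{i+1}K}\cap U^{+1}\bigr| .
\]

\begin{lemma}\label{lem:clean}
We have $\E X_K(U)\le C\area(U^{+2})/K$. If $\gamma\subset U$ is a path from $V$ to $V'$ whose labels are at most $K$, then some path in $U^{+1}$ from $V^{+1}$ to $V'^{+1}$ has weight at most $w(\gamma\cap I_K)+X_K(U)$.
\end{lemma}

\begin{proof}
The first claim follows from~\eqref{eq:important} and (D3) with $A=1+2/\xi$.

For the second, put $\rho=\rho_K$. We first find a path in $U^{+3\rho}$ from $V^{+3\rho}$ to $V'^{+3\rho}$ whose edges with labels above $-K$ all lie in $\gamma\cap I_K$. If $\rho<\delta$, then $\gamma$ itself will do. Otherwise let $G$ be the set of edges of $\omega_{-K}$ inside $U^{+3\rho}$. Let $\Gamma$ be a minimal subset of $\gamma\setminus\omega_{-K}$ such that $G\cup\Gamma$ connects $V$ to $V'$. Every $e\in\Gamma$ is pivotal for this connection. If $x_e$ is at distance more than $2\rho$ from $V\cup V'$, then $G\cup\Gamma$ has four arms in $x_e+A(\delta,\rho)$. In that annulus it lies between $\omega_{-K}$ and $\omega_K$, so $e\in I_K$. Now take a connecting path in $G\cup\Gamma$, and keep a minimal subpath from $V^{+3\rho}$ to $V'^{+3\rho}$.

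Repeat this step with $2K,4K,\dots$ in place of $K$, until $-2^iK$ is below every possible label. The neighborhoods grow by at most $1$ in total. The step with parameter $2^iK$ introduces only edges with labels at most $-2^iK$. So in the final path, every edge with label above $-K$ lies in $\gamma\cap I_K$. Every edge with label in $(-2^{i+1}K,-2^iK]$ lies in $I_{2^{i+1}K}$ and weighs at most $q(-2^iK)$.
\end{proof}

\section{Isotropy at a Fixed Scale}\label{sec:fixed}

The aim of this section is the following comparison between directions.

\begin{theorem}\label{thm:fixed}
Fix $a,t,\eps>0$ and $R>2a+6$. For all large $n$, and all $x,y,x',y'$ with $|x-y|=|x'-y'|=R$,
\[
\Pr\bigl[T(B(x',a+3),B(y',a+3))\le t+1\bigr]\ \ge\ \Pr\bigl[T(B(x,a),B(y,a))\le t\bigr]-\eps .
\]
\end{theorem}

\subsection{Critical Connections between Disks}

Draw the interfaces between the open and dual clusters of $\omega$ as disjoint simple loops. A loop is \emph{primal} if it is the exterior boundary of an open cluster, and \emph{dual} otherwise. Two loops are \emph{$\eps$-close} if they have parametrizations at uniform distance at most $\eps$.

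\begin{theorem}[{\cite[Theorem 1.2]{DKKMO}}]\label{thm:dkkmo}
For every $\eps>0$ there is $\delta_0>0$ such that the following holds for all $\delta<\delta_0$ and all angles $\alpha$. Critical bond percolation on $\delta\Z^2$ and on $e^{i\alpha}\delta\Z^2$ can be coupled so that, with probability at least $1-\eps$, every loop of either configuration that lies in $B(0,1/\eps)$ is $\eps$-close to a loop of the same type in the other.
\end{theorem}

The \emph{connection matrix} of a family of disks records which pairs are joined by an open path of $\omega$.

\begin{lemma}\label{lem:critical}
Fix finitely many disjoint closed disks $B_i$. Let $\theta_n$ be any rigid motions, and let $B_i'$ be $\theta_nB_i$ translated by a vector of length $o(1)$. The total variation distance between the laws of the connection matrices of $(B_i)$ and $(B_i')$ tends to $0$.
\end{lemma}

\begin{proof}
After a change of coordinates, the second configuration lives on a rotated grid, and $B_i'$ is an $o(1)$-translate of $B_i$. Let $2\rho$ be the least distance between two of the $B_i$. Fix a large $M$ and then a small $\eps$, and use the coupling of \cref{thm:dkkmo}. We exclude three events in each configuration.

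(a) \emph{Some cluster meeting a disk $B_i^{+1}$ leaves $B(0,M)$.} By (F1) this is unlikely for large $M$.

(b) \emph{Two distinct loops $\gamma,\beta\subset B(0,M+2)$ of diameter at least $\rho$ satisfy $\gamma\subset\beta^{+3\eps}$.} In this case there are four arms from $C\eps$ to $\rho/C$ around every square of the $\eps$-grid that $\gamma$ visits. There are at least $c\rho/\eps$ such squares. By (F2), the expected number of squares in $B(0,M+3)$ with these arms is $O(\eps^{-1+\xi})$. So the event has probability $O(\eps^\xi)$.

(c) \emph{For some $B_i=B(x,r)$, a cluster of diameter at least $\rho$ is at distance $r\pm6\eps$ from $x$.} For a finite set $P$ and $s<s'$ we have $\area(P^{+s'})\le(s'/s)^2\area(P^{+s})$, because each Voronoi cell is star-shaped about its site. So for a given cluster, the points of $B(x,1)$ at distance $r\pm7\eps$ from it have area $O(\eps)$. By RSW and BK, the expected number of clusters of diameter at least $\rho$ that meet $B(x,r+2)$ is bounded. Averaging over translations shows that the event has probability $O(\eps)$.

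Suppose that the coupling succeeds and none of these events occurs. Let $\cC$ be a cluster of one configuration that meets two of the disks. Let $\gamma$ be its exterior loop, let $\gamma'$ be an $\eps$-close primal loop of the other configuration, and let $\cC'$ be the cluster bounded by $\gamma'$. We claim that $\cC\subset\cC'^{+5\eps}$. By (c), this shows that $\cC'$ meets the corresponding two disks, which proves the lemma.

If two loops are $\eps$-close, then a point at distance more than $\eps$ from one of them is inside both or outside both, by winding numbers. Suppose that $z\in\cC$ is at distance more than $5\eps$ from $\cC'$. Then $B(z,4\eps)$ lies either outside $\gamma'$, or inside a dual loop $\beta'$ that is itself inside $\gamma'$. The first case is impossible, since $z$ is inside $\gamma$. In the second case, let $\beta$ be a dual loop of the first configuration that is $\eps$-close to $\beta'$. It surrounds $z$, and therefore surrounds $\gamma$. By (b), some $x\in\gamma$ is at distance more than $3\eps$ from $\beta$. Then $B(x,2\eps)$ lies inside $\beta'$, and hence inside $\gamma'$. But $\gamma'$ passes within $\eps$ of $x$, a contradiction.
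\end{proof}

\subsection{Pivotal Edges and Pivotal Disks}

Fix $\rho\le1$. For a configuration $\sigma$, let $\cP(\sigma)$ be the partition of the vertices of $\partial\Lambda_\rho$ given by open paths in $\Lambda_\rho$. For a set $Z$ of edges in $\Lambda_\rho$, put
\[
\Pi(Z)=\bigl(\cP(\omega),\cP(\omega\cup Z)\bigr),\qquad Y(Z)=\{\cP(\omega)\ne\cP(\omega\cup Z)\}.
\]
Let $Z_0$ consist of one edge $e$ with $x_e=0$. For $\eta\le\rho/2$, let $Z_\eta$ be the set of edges contained in $B(0,\eta)$. Kesten's arm separation theorem~\cite{Kes87,Nol08,DMT21} gives the standard bounds
\begin{equation}\label{eq:pivotal}
c\,\pi(\delta,\rho)\le\Pr[Y(Z_0)]\le\pi(\delta,\rho),\qquad c\,\pi(\eta,\rho)\le\Pr[Y(Z_\eta)]\le\pi(\eta,\rho).
\end{equation}
Seen from far away, a pivotal edge and a pivotal disk look alike.

\begin{lemma}\label{lem:mixing}
For all $\eps,\rho>0$ there is $\eta\in(0,\rho/2)$ such that, for small $\delta$, the law of $\Pi(Z_0)$ given $Y(Z_0)$ and the law of $\Pi(Z_\eta)$ given $Y(Z_\eta)$ are within $\eps$ in total variation.
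\end{lemma}

This is a form of the coupling property of~\cite{GPS13}. We also need to bound the chance that many edges are pivotal together. For a finite set $S$ of edges, let $\cJ(S)$ be the event that $\omega$ has four arms in every annulus $x_e+A(r,R)$, with $e\in S$ and $\delta\le r<R\le\rho$, that contains no edge of $S$. The next bound uses the idea of annulus structures from~\cite{GPS10}.

\begin{lemma}\label{lem:annuli}
Let $W$ be a bounded region and $k\ge1$. Then
\[
\sum_{S\subset W,\ |S|=k}h^k\Pr[\cJ(S)]\le\bigl(Ck^{-\xi/2}\bigr)^k .
\]
The sets containing two edges within distance $s$ of each other contribute at most $C_ks^\xi$. The constants depend only on $\rho$, on the diameter of $W$ and, for $C_k$, on $k$.
\end{lemma}

Both lemmas are proved in the appendix.

\subsection{Expanding around Criticality}

Fix $K\ge1$ and disjoint closed disks $B,B'$. Fix a bounded region $W$ at positive distance from them, whose boundary has zero area. Define truncated weights by
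\[
\tilde w(e)=\begin{cases}0&\lambda_e\le-K,\\ q(\lambda_e)&-K<\lambda_e\le K,\\ \infty&\lambda_e>K\end{cases}
\quad(x_e\in W),\qquad
\tilde w(e)=\begin{cases}0&\lambda_e\le0,\\ \infty&\lambda_e>0\end{cases}
\quad(x_e\notin W).
\]
Let $\tilde T(B,B';W)$ be the $\tilde w$-distance from $B$ to $B'$.

\begin{lemma}\label{lem:truncated}
For every $t>0$, uniformly over rigid motions $\theta$,
\[
\Pr[\tilde T(\theta B,\theta B';\theta W)\le t]-\Pr[\tilde T(B,B';W)\le t]\longrightarrow0 .
\]
\end{lemma}

\begin{proof}
\emph{The series.} Let $f$ be the indicator of $\{\tilde T\le t\}$, viewed as a function of the weights. Identify $\omega$ with the weights that are $0$ on open edges and $\infty$ on closed ones. For an edge of $W$, subtract the law of this critical weight from the law of $\tilde w(e)$, and let $\varsigma$ be the restriction of the difference to $[0,\infty)$. This signed measure has total variation at most $3Kh$.

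Let $\Delta_{e,s}f$ be the change in $f$ when the weight of $e$ is replaced by its minimum with $s$. With all other weights fixed, the average of $\Delta_{e,s}f$ over a critical weight at $e$ is $\frac12(f|_{w(e)=s}-f|_{w(e)=\infty})$. So averaging $f$ over $\tilde w(e)$ is the same as averaging $f+2\int\Delta_{e,s}f\,\varsigma(ds)$ over a critical weight. Doing this for every edge of $W$ gives
\[
\Pr[\tilde T\le t]=\sum_{k\ge0}\frac{2^k}{k!}\sum_{\be}\int\E\bigl[\Delta_{e_1,s_1}\cdots\Delta_{e_k,s_k}f(\omega)\bigr]\,\varsigma(ds_1)\cdots\varsigma(ds_k),
\]
where $\be=(e_1,\dots,e_k)$ runs over tuples of distinct edges of $W$.

For $J\subset[k]$, let $g_\be(J)$ be the indicator that $\omega\cup\{e_i:i\in J\}$ connects $B$ to $B'$. Thus $g_\be$ is a random Boolean function. On the event $g_\be=\phi$, the expression inside the expectation equals
\[
\sum_{J\subset[k]}(-1)^{k-|J|}\max\Bigl\{\phi(J'):J'\subset J,\ \sum_{i\in J'}s_i\le t\Bigr\}.
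\]
This has absolute value at most $2^k$, and it vanishes unless $\phi$ depends on all $k$ coordinates. Call such a $\phi$ \emph{full}. We obtain
\begin{equation}\label{eq:series}
\Pr[\tilde T\le t]=\sum_{k\ge0}\ \sum_{\phi\text{ full}}c_n(\phi)N_n(\phi),\qquad
N_n(\phi)=\frac{h^k}{k!}\sum_\be\Pr[g_\be=\phi].
\end{equation}
Here $|c_n(\phi)|\le(12K)^k$, and $c_n(\phi)$ does not depend on $B$, $B'$ or $W$.

If $g_\be$ is full, then each $e_i$ is pivotal in a configuration that agrees with $\omega$ off $S=\{e_1,\dots,e_k\}$. So $\cJ(S)$ holds, provided its radius parameter is less than half the distance from $W$ to $B\cup B'$. By \cref{lem:annuli}, the $k$th term of~\eqref{eq:series} is at most $(CKk^{-\xi/2})^k$ in absolute value, uniformly in $n$ and $\theta$. It therefore suffices to show, for each fixed full $\phi$, that applying $\theta=\theta_n$ changes $N_n(\phi)$ by $o(1)$. For $k=0$ this is \cref{lem:critical}.

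\emph{Trading edges for disks.} Let $k\ge1$ and fix a small $\rho$. Let $\sum'$ denote the sum over tuples whose points $x_{e_i}$ are pairwise at least $4\rho$ apart. By \cref{lem:annuli}, the other tuples contribute $O(\rho^\xi)$ to $N_n(\phi)$. For the tuples in $\sum'$, the boxes $x_{e_i}+\Lambda_\rho$ are disjoint and avoid $B\cup B'$.

Fix $\eps>0$ and take $\eta$ from \cref{lem:mixing}. Define $g^\eta_\be$ like $g_\be$, but opening all edges in $B(x_{e_i},\eta)$ instead of the edge $e_i$. The functions $g_\be$ and $g^\eta_\be$ are computed by the same rule from the edges outside the boxes and the $k$ pairs of partitions $\Pi$ belonging to the boxes. These $k+1$ inputs are independent. The outcome can be full only if the event $Y$ holds in every box. Put $p_0=\Pr[Y(Z_0)]$ and $p_\eta=\Pr[Y(Z_\eta)]$. By the symmetries of the grid, these numbers are the same for every edge. \cref{lem:mixing} gives
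\[
\bigl|p_0^{-k}\Pr[g_\be=\phi]-p_\eta^{-k}\Pr[g^\eta_\be=\phi]\bigr|\le k\eps .
\]
By~\eqref{eq:key} and~\eqref{eq:pivotal}, $hp_0\le C_\rho\delta^2$ and $p_\eta\ge c_{\rho,\eta}$. Hence
\begin{equation}\label{eq:disks}
k!\,N_n(\phi)=\Bigl(\frac{hp_0}{\delta^2p_\eta}\Bigr)^k\,\delta^{2k}\,{\sum_\be}'\Pr[g^\eta_\be=\phi]+O_\rho(\eps)+O(\rho^\xi).
\end{equation}
The prefactor is bounded in $n$ and does not depend on $\theta$.

The function $g_\be^\eta$ is determined by the connection matrix of $B$, $B'$ and the $k$ small disks. For $z\in W^k$, let $P_n(z)$ be the probability that the disks $B,B',B(z_1,\eta),\dots,B(z_k,\eta)$ produce $\phi$ by this rule. Write the sum in~\eqref{eq:disks} as the integral of a step function, and pull it back by $\theta$. By \cref{lem:critical} and bounded convergence,
\[
\delta^{2k}\,{\sum_\be}'\Pr[g^\eta_\be=\phi]=2^k\int_{\{z\in W^k:\ |z_i-z_j|\ge4\rho\text{ for }i\ne j\}}P_n(z)\,dz+o(1),
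\]
both for the original sets and for their images under $\theta$. Let $n\to\infty$, then $\eps\to0$, then $\rho\to0$.
\end{proof}

\subsection{Removing the Truncation}

\begin{proof}[Proof of \cref{thm:fixed}]
By RSW we can choose $M$ so that, with probability at least $1-\eps$, there are $\lfloor t\rfloor+1$ disjoint dual circuits of $\omega$ in $B(x,M-1)$ surrounding $B(x,2R)$. An edge with positive label has $w$-weight and $\tilde w$-weight at least $1$. So on this event, a path from $B(x,2R)$ whose weight of either kind is less than $\lfloor t\rfloor+1$ stays in $B(x,M-1)$. The same applies around $x'$. By (D2) and \cref{lem:clean}, we can choose $K$ so that, for large $n$, $q(K)>t$ and $\E X_K(B(x',M))\le\eps$.

Let $J=\lceil t/\eps\rceil$. Put $B_i=B(x,a+i/J)$ and $B_i'=B(y,a+i/J)$, and for $0\le i<J$ put
\[
W_i=B(x,M)\setminus(B_{i+1}\cup B'_{i+1}).
\]
When $T(B_0,B_0')\le t$ and the dual circuits exist, select a path $\gamma\subset B(x,M-1)$ from $B_0$ to $B'_0$ of weight at most $t$. Its labels are at most $K$, and at most $t$ of them are positive. Each edge meets at most two of the $J$ sets $(B_{i+1}\setminus B_i)\cup(B'_{i+1}\setminus B'_i)$. So there is an index $i$ such that, with probability at most $2\eps$, an edge of $\gamma$ with positive label meets the $i$th set. When no such edge does, $\tilde w\le w$ along a minimal subpath of $\gamma$ from $B_i$ to $B_i'$. Thus
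\[
\Pr[\tilde T(B_i,B'_i;W_i)\le t]\ge\Pr[T(B_0,B'_0)\le t]-3\eps .
\]

There are only $J$ possible indices. By \cref{lem:truncated}, for large $n$ we lose at most another $\eps$ by applying the rigid motion that takes $(x,y)$ to $(x',y')$. Take a path of $\tilde w$-weight at most $t$ between the moved disks. Except with probability $\eps$, it stays in $B(x',M-1)$. A minimal subpath $\gamma'$ from $B(x',a+2)$ to $B(y',a+2)$ then lies in the moved copy of $W_i$. So its labels are at most $K$, and $w(\gamma'\cap I_K)\le t$. \cref{lem:clean} turns it into a path from $B(x',a+3)$ to $B(y',a+3)$ of weight at most $t+X_K(B(x',M))$. This is at most $t+1$ except with probability $\eps$. The total loss is $6\eps$, and $\eps$ was arbitrary.
\end{proof}

\section{From a Fixed Scale to the Limit Shape}\label{sec:shape}

\subsection{Slow Blocks and Fast Blocks}

We use one counting fact. For all $k,\eps>0$ there is $\eps_1(k,\eps)>0$ with the following property. Suppose that each site of $\Z^2$ is \emph{bad} with probability at most $\eps_1(k,\eps)$, and that sites pairwise more than $k$ apart in $\ell_\infty$ are bad independently. Then, for a given starting site and with probability at least $1-2^{-N}$,
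\begin{equation}\label{eq:peierls}
\text{every sequence of $N$ distinct sites with steps at most $k$ has at most $\eps N$ bad sites.}
\end{equation}
Indeed, there are at most $(2k+1)^{2N}2^N$ choices of a sequence and a subset of it. A subset of size more than $\eps N$ contains at least $\eps N/(2k+1)^2$ sites that are bad independently.

\begin{lemma}\label{lem:slow}
Let $\eps\le1/4$ and $\ell=\eps R\ge1$. Suppose that for every $z\in\ell\Z^2$,
\[
\Pr[T(B(z,\ell),B(z,R)^c)<t]\le\eps_1(3/\eps,\eps).
\]
Fix $z_0\in\ell\Z^2$. With probability at least $1-2^{-N}$, every path that starts in $B(z_0,\ell)$ and ends more than $N(R+\ell)$ from its start has weight at least $(1-\eps)Nt$.
\end{lemma}

\begin{proof}
Given $z_i$, take the vertex of the path that follows its last visit to $B(z_i,R)$, and let $z_{i+1}$ be a nearest point of $\ell\Z^2$. Then $|z_{i+1}-z_i|\le R+\ell$, and the points $z_0,\dots,z_{N-1}$ are defined and distinct. The path contains edge-disjoint pieces from $B(z_i,\ell)$ to $B(z_i,R)^c$ for $0\le i<N$. Apply~\eqref{eq:peierls}.
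\end{proof}

Next let $\mathcal L$ be the image of $R\Z^2$ under a rigid motion, and let $a\le R/10$ and $k\ge2$. Call $z\in\mathcal L$ \emph{fast}, with parameters $t$ and $b$, if both of the following hold:
\begin{itemize}
\item a circuit of weight at most $b$ in $B(z,2a)$ surrounds $B(z,a)$;
\item for each of the four neighbors $z'$ of $z$, a path of weight at most $t$ in $B(z,kR)$ joins $B(z,a)$ to $B(z',a)$.
\end{itemize}

\begin{lemma}\label{lem:fast}
Let $\eps\le1/2$, and suppose that each site is fast with probability at least $1-\eps_1(2k,\eps)$. Fix a rectangle of $\mathcal L$ with $N$ columns and $N'$ rows. With probability at least $1-N2^{-N'}$, a path of weight at most $(t+b)N/(1-\eps)$ joins the $a$-neighborhoods of its left and right sides and stays within distance $kR$ of the rectangle.
\end{lemma}

\begin{proof}
By~\eqref{eq:peierls}, with the stated probability every top-to-bottom path of sites, with diagonal steps allowed, contains at least $(1-\eps)N'$ fast sites. By planar duality and Menger's theorem, there are then at least $(1-\eps)N'$ disjoint left-to-right nearest-neighbor paths of fast sites. One of them has at most $N/(1-\eps)$ sites. Along it, the circuits and connecting paths intersect consecutively.
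\end{proof}

These lemmas first give crude bounds that are uniform in $n$. An \emph{$(x,a,r)$-web} is a connected set of edges that meets $B(x,a)$, contains a circuit in $B(x,2r)$ surrounding $B(x,r)$, and has total weight at most $C_0r$. Every path from $B(x,r)$ to $B(x,2r)^c$ meets such a web.

\begin{lemma}\label{lem:crude}
There are constants $c_0,C_0,a_0$ such that for all $x$ and all $r\ge a\ge a_0$:
\begin{enumerate}
\item[(i)] $\Pr[T(B(x,r),B(x,2r)^c)\le c_0r]\le Ce^{-cr}$;
\item[(ii)] an $(x,a,r)$-web exists with probability at least $1-Ce^{-ca}$.
\end{enumerate}
\end{lemma}

\begin{proof}
A path of weight less than $1$ lies in $\omega_{-1}$. So by (F3), \cref{lem:slow} applies with $\eps=1/4$, $t=1$ and a large constant $R$. A union bound over the $O(r^2)$ starting sites gives (i).

For (ii), take $k=2$, $\eps=1/2$ and $\mathcal L=10a_1\Z^2$, where the disk radius $a_1$ is a large constant. The circuit and paths required of a fast site can be assembled from crossings of a bounded number of rectangles with sides proportional to $a_1$. We leave enough room that each rectangle may be shortened and widened by $1$ on every side. By (F3), $\omega_1$ crosses all these rectangles with probability as close to $1$ as we wish. By \cref{lem:clean} with $K=1$, the crossing of a rectangle $U$ can be replaced by one of weight at most $q(1)|I_1\cap U|+X_1(U)$. By (D1) and~\eqref{eq:important}, this has bounded mean. Markov's inequality now gives constants $t,b$ for which \cref{lem:fast} applies.

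It follows that an axis-parallel rectangle with sides comparable to $s$ has a lengthwise crossing of weight $O(s)$, except with probability $Ce^{-cs}$. Build the web from a bounded number of such crossings at each scale $s=r,r/2,r/4,\dots$, down to scale $a$. The weights and the failure probabilities sum to the stated bounds.
\end{proof}

\subsection{Concentration}

For an integer $R$, let $T_R=T\bigl(B(0,\sqrt R),B((R,0),\sqrt R)\bigr)$. Write $o_R(1)$ for quantities that tend to $0$ as $R\to\infty$, uniformly in large $n$.

The two centers have webs with $a=\sqrt R$ and $r=2R$, with probability $1-o_R(1)$. These webs intersect: their circuits either meet or are nested, and in the second case one web crosses the inner circuit. Put $C_1=4C_0$. Using also \cref{lem:crude}(i), with probability $1-o_R(1)$ we have
\begin{equation}\label{eq:linear}
c_0R/4\le T_R\le C_1R .
\end{equation}
By \cref{lem:crude}(i) again, there is a constant $k\ge2$ such that, for each $z$ and with probability $1-o_R(1)$,
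\begin{equation}\label{eq:local}
\text{every path from $B(z,R)$ of weight at most $2C_1R$ stays in $B(z,kR)$.}
\end{equation}

\begin{lemma}\label{lem:conc}
Every subsequence of indices $n$ has a further subsequence, and a number $\nu\in[c_0/4,C_1]$, with the following property. For every $\eps>0$ there are arbitrarily large $R$ such that $\Pr[\,|T_R/R-\nu|>\eps\,]\le\eps$ for all large $n$ in that subsequence.
\end{lemma}

\begin{proof}
Let $\tau_R=\min(T_R/R,C_1)$. Pass to a subsequence along which $\E\tau_R$ converges, for every $R$, to some $\bar\tau(R)$. Put $\nu=\liminf_{R\to\infty}\bar\tau(R)$. By~\eqref{eq:linear}, $\nu\in[c_0/4,C_1]$.

Fix $N$, and let $\tau_R^{(i)}$ be the translate of $\tau_R$ by $(iR,0)$. Join consecutive paths by webs with $a=r=\sqrt R$. By~\eqref{eq:linear}, with probability $1-o_R(1)$,
\[
\tau_{NR}\le\frac1N\sum_{i=0}^{N-1}\tau_R^{(i)}+\frac{C_0}{\sqrt R}.
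\]
By~\eqref{eq:local}, each $\tau_R^{(i)}$ agrees, with probability $1-o_R(1)$, with the version in which paths are confined to $B((iR,0),kR)$. The confined variables are bounded, identically distributed and $2k$-dependent. So their average has variance $O(1/N)$, and
\[
\E(\tau_{NR}-\E\tau_R)_+\le CN^{-1/2}+o_R(1).
\]
Let $R\to\infty$ along values with $\bar\tau(R)\to\nu$. The definition of $\nu$ gives $\bar\tau(NR)\ge\nu-o_R(1)$. Since $\E|Y|=2\E Y_+-\E Y$ for any bounded $Y$,
\[
\limsup_n\E|\tau_{NR}-\nu|\le2CN^{-1/2}+o_R(1).
\]
Take $N$ large and then $R$ large, and use~\eqref{eq:linear} to remove the truncation at $C_1$.
\end{proof}

\subsection{Convergence to the Disk}

\begin{proof}[Proof of \cref{thm:main}]
In our units the time constant is $\tilde\mu_n=L(h_n)\mu_{\D_n}/m_n$. Take a subsequence and a number $\nu$ as in \cref{lem:conc}. We show that $\tilde\mu_n\to\nu$ uniformly on the unit circle along this subsequence. Since every subsequence contains one of this kind, both claims of the theorem follow. By continuity of $\tilde\mu_n$, it is enough to bound $\tilde\mu_n(u)$ uniformly over unit vectors $u$ of rational slope. Fix a small $\eps>0$.

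\paragraph{Upper bound.} Put $a=\sqrt R+3$, $b=C_0a$ and $t=(\nu+\eps)R+1$. Choose $R$ from \cref{lem:conc}, large and with a small enough failure probability. \cref{thm:fixed} transfers the bound $T_R\le(\nu+\eps)R$ to every direction. With~\eqref{eq:local} and \cref{lem:crude}(ii), we see that for all large $n$, every site of every rotated copy of $R\Z^2$ is fast with probability at least $1-\eps_1(2k,\eps)$.

Fix such an $n$, and let $y$ be a distant grid point in direction $u$. Apply \cref{lem:fast} to a rectangle along the segment $[0,y]$, with $N=\lfloor|y|/R\rfloor$ columns and $\lceil\eps N\rceil$ rows. With probability tending to $1$ as $|y|\to\infty$, it gives a path from $B(0,2\eps|y|)$ to $B(y,2\eps|y|)$ of weight at most $(t+b)N/(1-\eps)$.

Let $a'$ be a large constant. With probability at least $3/4$, there are a $(0,a',2\eps|y|)$-web and a $(y,a',2\eps|y|)$-web, and the path meets both. The cost of joining $0$ and $y$ to their webs is tight as $|y|\to\infty$, because all weights are finite. Since $T(0,y)/|y|\to\tilde\mu_n(u)$ in probability,
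\[
\tilde\mu_n(u)\le\frac{t+b}{(1-\eps)R}+4C_0\eps\le\nu+C\eps .
\]

\paragraph{Lower bound.} Now put $\ell=\eps R$ and $t=(\nu-(2C_0+2)\eps)R$. Suppose that a path of weight at most $t+1$ joins the disks of radius $\ell+3$ about $0$ and $(R,0)$. If both centers have webs with $a=\sqrt R$ and $r=\ell+3$, then
\[
T_R\le t+1+2C_0(\ell+3)<(\nu-\eps)R
\]
for large $R$. So by \cref{lem:conc,lem:crude}, we can choose $R$ to make the probability of such a path as small as we wish, for all large $n$. By \cref{thm:fixed}, the same is true of $\Pr[T(B(z,\ell),B(z',\ell))\le t]$, uniformly over all $z,z'$ with $|z-z'|=R$.

A path from $B(z,\ell)$ to $B(z,R)^c$ meets one of $O(1/\eps)$ such disks $B(z',\ell)$. Hence we can arrange the hypothesis of \cref{lem:slow} for all large $n$. That lemma gives
\[
\tilde\mu_n(u)\ge\frac{(1-\eps)t}{R+\ell}\ge\nu-C\eps .
\]
As $\eps$ was arbitrary, the proof is complete.
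\end{proof}

\section{Conclusion}\label{sec:conclusion}

Independent weights on the square grid can approximate Euclidean distance to any prescribed relative accuracy. It is enough to take a distribution that is regular at its median and raise it to a high power. In particular, a negative answer to \cref{q:exact} cannot come from a bound on $\Err(\D)$ that is uniform in $\D$. We expect the answer to be negative, but we have not proved this.

\medskip

Our proof gives no rate of convergence. So although it shows that error below $1\%$ is attainable, it does not certify the particular distributions simulated in~\cite{CCDFPS25}. Two-point distributions also fall outside \cref{thm:main}, since they cannot satisfy (D1)--(D3) together. It would be interesting to remove the regularity at the median altogether.

\begin{question}
Is it true that $\Err(\D)\to0$ whenever $\sup_{t\ge0}\D([t,2t])\to0$?
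\end{question}

This includes distributions whose quantile function has a huge jump at $1/2$. For those, the cost of a path behaves like its length inside critical clusters, and \cref{lem:clean} no longer makes it negligible. Finally, \cref{q:approx} remains open on $\Z^3$, where no analogue of \cref{thm:dkkmo} is known to us.

\appendix

\section{Proofs}

\subsection{Proof of \cref{lem:mixing}}

Let $C_2\ge1$ be the constant in the first inequality of (F2). Fix $\eps_0>0$ with $2C_2^2\eps_0^{1/3}\le1/2$. We will choose constants $m$ and $\tau$, then a large $N$, and finally $\eta$. Put $s_j=(4m)^j\eta$ and $A_j=A(s_j,ms_j)$ for $0\le j<2N$, with $\eta$ so small that $s_{2N+1}\le\rho$.

\paragraph{Regular annuli.} The \emph{near} boundary of $A_j$ is its inner boundary if $j$ is even, and its outer boundary if $j$ is odd. The other boundary is the \emph{far} one. Explore all interface arcs in $A_j$ that have an endpoint on the near boundary, and let $\Gamma_j$ be the outcome. Given $\Gamma_j$, the unrevealed edges are still independent and critical. Call $A_j$ \emph{regular} if exactly four of the arcs cross it and their far endpoints are pairwise at least $\tau s_j$ apart. In that case $A_j$ has exactly two crossing clusters. Also, $\Gamma_j$ then determines which vertices of the near boundary are connected in $A_j$, and which belong to each crossing cluster.

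We can choose $m$ and $\tau$ so that, for small $\delta$,
\begin{equation}\label{eq:regular}
\Pr[\cA(s_j,ms_j)\text{ holds and $A_j$ is not regular}]\le\eps_0\,\pi(s_j,ms_j).
\end{equation}
Indeed, by Reimer's inequality and (F1), three crossing clusters have probability at most $Cm^{-c}\pi(s_j,ms_j)$. This fixes $m$, after which $\pi(s_j,ms_j)$ is bounded below. A crossing arc ends within $\tau^{1/4}s_j$ of a corner with probability $O(\tau^c)$. Away from the corners, two far endpoints within $\tau s_j$ of each other force three half-plane arms from $C\tau s_j$ to $c\tau^{1/4}s_j$, at one of $O(1/\tau)$ locations. By (F1) this has probability $O(\tau^{1/2})$. This fixes $\tau$.

\paragraph{Gluing.} For even $j$, let $G_j$ be the event that $A_j$ and $A_{j+1}$ are regular and $\cA(s_j,ms_{j+1})$ holds. There is $c_1=c_1(m,\tau)>0$ such that
\begin{equation}\label{eq:glue}
\Pr[G_j\mid\Gamma_j,\Gamma_{j+1}]\ge c_1\qquad\text{whenever $A_j$ and $A_{j+1}$ are regular.}
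\end{equation}
To see this, note that the crossing arcs cut a regular annulus into four sectors, alternately primal and dual. In a primal sector, a revealed open path of the crossing cluster joins the two far endpoints, and the region between this path and the far boundary is unrevealed. The dual sectors have the dual property.

Choose four disjoint corridors of width $c\tau s_j$ in $A(ms_j,s_{j+1})$ that join the sectors of $A_j$ to sectors of $A_{j+1}$ of the same type, in cyclic order. Prolong each corridor at both ends by a hook of radius $\tau s_j/4$ that enters the sector and turns around one of its far endpoints. A path running along a prolonged corridor must hit the revealed paths at both ends. Between those hits it uses only unrevealed edges of the corridor and its two sectors. By RSW and FKG, each of the two open and two dual connections is therefore made with probability bounded below. The four connections use disjoint sets of unrevealed edges, which proves~\eqref{eq:glue}.

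Using an independent uniform variable $V_j$, thin $G_j$ to an event $\hat G_j$ for which~\eqref{eq:glue} is an equality.

\paragraph{Forgetting the center.} Let $Z$ be $Z_0$ or $Z_\eta$. Put $\Pi^j=(\cP(\omega\setminus\Lambda_{s_j}),\cP(\omega\cup\Lambda_{s_j}))$. Its two components differ exactly on $\cA(s_j,\rho)$. For a regular $A_j$, let $H_j$ be the event that its two crossing clusters are connected within $\Lambda_{ms_j}$ in $\omega\cup Z$ but not in $\omega$. Any open path from outside enters and leaves $\Lambda_{s_j}$ through these two clusters. So $Y(Z)$ implies $H_j$, and $H_j$ implies $\Pi(Z)=\Pi^j$. For the same reason, $H_j$ and $H_{j+1}$ are equivalent on $G_j$.

For even $j$, let $\cF_j$ be generated by the edges of $\Lambda_{s_j}$, the variables $V_i$ with $i<j$, and $\Gamma_j$. Then $\hat G_j\in\cF_{j+2}$, and $H_j\in\cF_j$. When $A_{j+1}$ is regular, $\Pi^{j+1}$ is determined by $\Gamma_{j+1}$ and the edges outside $\Lambda_{ms_{j+1}}$. Hence, for any set $\mathcal E$ of pairs of distinct partitions, on the event that $A_j$ is regular,
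\begin{equation}\label{eq:forget}
\Pr[\hat G_j,\ \Pi(Z)\in\mathcal E\mid\cF_j]=\mathbf 1_{H_j}\,c_1\Pr[A_{j+1}\text{ is regular},\ \Pi^{j+1}\in\mathcal E].
\end{equation}
The last probability does not depend on $Z$. If $\mathcal E$ consists of all pairs of distinct partitions, then by~\eqref{eq:regular} and (F2) it is at least $(1-C_2\eps_0)\pi(s_{j+1},\rho)\ge\frac12\pi(s_{j+1},\rho)$. On the other hand, $\Pr[Y(Z)\mid\cF_j]\le\mathbf 1_{H_j}\pi(s_{j+1},\rho)$. So under the measure conditioned on $Y(Z)$, the event $\hat G_j$ has probability at least $c_1/2$ given $\cF_j$, whenever $A_j$ is regular.

\paragraph{Two copies.} Take two independent configurations, the first with $Z_0$ and the second with $Z_\eta$. Let $\kappa$ be the first even $j<2N$ for which $\hat G_j$ holds in both, with $\kappa=\infty$ if there is none. Applying~\eqref{eq:forget} to both copies gives
\[
\Pr[\kappa=j,\ \Pi(Z_0)\in\mathcal E,\ Y(Z_\eta)]=\Pr[\kappa=j,\ Y(Z_0),\ \Pi(Z_\eta)\in\mathcal E].
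\]
So the total variation distance in the lemma is at most $\Pr[\kappa=\infty\mid Y(Z_0),Y(Z_\eta)]$.

Let $r=\delta$ for the first copy and $r=\eta$ for the second. The event $Y(Z)$ forces four arms in every subannulus of $A(r,\rho)$. Choose $\lceil N/3\rceil$ of the $N$ even annuli. Apply~\eqref{eq:regular} to these, and use independence and (F2) for the gaps between them. A union bound over the choices gives
\[
\Pr[Y(Z),\text{ at least $N/3$ even annuli are not regular}]\le2^N\eps_0^{N/3}C_2^{2N}\pi(r,\rho)\le2^{-N}\pi(r,\rho).
\]
By~\eqref{eq:pivotal}, except with conditional probability $C2^{-N}$, at least $N/3$ even annuli are regular in both copies. At each of them, $\hat G_j$ occurs in both copies with conditional probability at least $c_1^2/4$, given the past. The total variation distance is thus at most $C2^{-N}+(1-c_1^2/4)^{N/3}$, which is less than $\eps$ for large $N$. \qed

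\subsection{Proof of \cref{lem:annuli}}

Measure the distance between edges by the $\ell_\infty$ distance between their midpoints, and put $r_j=2^{-j}\rho$. Choose nested sets $S_0\subset S_1\subset\cdots$, where $S_j$ is a maximal subset of $S$ with pairwise distances at least $r_j$. Every edge of $S$ is at distance less than $r_j$ from $S_j$. The \emph{level} $j(e)$ is the first $j$ with $e\in S_j$. Distinct edges are at least $\delta/2$ apart, so $r_{j(e)}\ge\delta/4$. We first show that
\begin{equation}\label{eq:product}
\Pr[\cJ(S)]\le C^k\prod_{e\in S}\pi(\delta,r_{j(e)}).
\end{equation}

The \emph{shells} of $e$ are the annuli $x_e+A(r_{i+1},r_i)$ with $i\ge j(e)+3$ and $r_{i+1}\ge10\delta$. Call such a shell \emph{blocked} if some edge of $S$ is at a distance in $[r_{i+2},r_{i-1}]$ from $e$. Unblocked shells contain no edge of $S$. They are also pairwise disjoint. Indeed, if $j(e)\le j(e')$ and the two edges are at distance $d$, then $d\ge r_{j(e')}$. So the shells of $e'$ lie within $d/8$ of $x_{e'}$, and any shell of $e$ that meets one of them is blocked by $e'$.

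There are at most $5k$ blocked shells. Suppose that the $i$th shell of $e$ is blocked by $e'$, and take $e''\in S_{i+3}$ at distance less than $r_{i+3}$ from $e'$. Then $e''\ne e$, and $e''$ is at distance less than $r_{i-2}$ from $e$. Since $e\in S_{i-2}$, we get $i-1\le j(e'')\le i+3$. Charge the shell to $e''$. For a given $e''$ there are five possible values of $i$. For each of them, at most one $e\in S_{i-3}$ is at distance less than $r_{i-2}$ from $e''$.

The maximal runs of unblocked shells therefore form at most $6k$ disjoint annuli. On $\cJ(S)$, each of them has four arms. Independence and (F2) give~\eqref{eq:product}.

By~\eqref{eq:key}, an edge of level $j$ contributes a factor of at most $C\delta^22^{(2-\xi)j}$ to $h^k\Pr[\cJ(S)]$. It lies in $W$ and, if $j\ge1$, within $r_{j-1}$ of $S_{j-1}$. So once the lower levels are chosen, it has at most $C\delta^{-2}\min(1,k4^{-j})$ possible positions. Put $a_j=C2^{(2-\xi)j}\min(1,k4^{-j})$, so that $\sum_ja_j\le Ck^{1-\xi/2}$. Summing over the numbers $k_j$ of edges at each level,
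\[
\sum_Sh^k\Pr[\cJ(S)]\le\sum_{k_0+k_1+\cdots=k}\ \prod_j\frac{a_j^{k_j}}{k_j!}=\frac{(\sum_ja_j)^k}{k!}\le\bigl(Ck^{-\xi/2}\bigr)^k .
\]
If two edges are within distance $s$, then one of them has a level $j$ with $r_j\le s$. Such sets contribute at most $(\sum_ja_j)^{k-1}\sum_{r_j\le s}a_j\le C_ks^\xi$. \qed

\subsection{Proof of \cref{cor:examples}}

In each case we check (D1)--(D3) along an arbitrary sequence of parameters.

\emph{Case 1.} Let $Q_X$ be the quantile function of $X$, and put $\kappa=1/(x_0F'(x_0))$. Then $\log Q_X(\frac12+s)=\log x_0+\kappa s+o(s)$ as $s\to0$. Take $h=1/\beta$. We get $m=\Theta(x_0^\beta)$ and $q(\lambda)\to e^{\kappa(\lambda+1)}$ for every $\lambda$, which gives (D1) and (D2). The expansion and the monotonicity of $Q_X$ give $Q_X(\frac12-s)\le x_0e^{-cs}$ for all $s\in(0,\frac12)$. So $q(-\lambda)\le Ce^{-c\lambda}$, which gives (D3).

\emph{Case 2.} The scale parameter does not affect $\Err$, so take it to be $1$. For shape parameter $\alpha$, the distribution function satisfies $e^{-t}t^\alpha\le\Gamma(1+\alpha)F(t)\le t^\alpha$. Hence $F(\alpha^2)\to1$ as $\alpha\to0$. For small $\alpha$ and $0<u\le3/4$ it follows that $Q(u)\le\alpha^2$, and so
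\[
1\le\frac{Q(u)}{(u\,\Gamma(1+\alpha))^{1/\alpha}}\le e^\alpha .
\]
The three conditions now follow from Case 1, with $X$ uniform on $(0,1)$ and $\beta=1/\alpha$.

\emph{Case 3.} Here $m=1$ and $q(\lambda)=1$ for $-2<\lambda\le2$. For $\lambda>2$ we have $q(\lambda)\ge e^{1/h}\to\infty$. For $\lambda\ge2$ we have $q(-\lambda)\le e^{-2\lambda}$, because $q(-\lambda)=0$ once $\lambda\ge1/(2h)$.

Finally, the distributions in Cases 2 and 3 have finite mean. Choose one with $\Err(\D)<\eps/2$, and rescale it so that the minimum of $\mu_\D$ on the unit circle is $1$. Then $\E\dist_w(u,v)=(1\pm\eps)\|u-v\|_2$ for all sufficiently distant $u$ and $v$. \qed

\end{document}
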